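\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\FF}{\mathcal F}
\newcommand{\Adm}{\mathcal A_{d,\varepsilon}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\CLS}{C_{\rm LS}}
\newcommand{\CCLS}{C_{\rm CLS}}
\DeclareMathOperator{\tr}{tr}

\title{{\bf Complete logarithmic Sobolev inequality and subgaussian matrix concentration for log-concave measures}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

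\begin{abstract}
For a log-concave measure on $\rr^n$, the logarithmic Sobolev inequality for real functions is shown to imply the logarithmic Sobolev inequality for matrix-valued functions. The loss is a universal factor, independent of $n$ and of the size of the matrices. No uniform convexity of the potential is assumed. We deduce subgaussian concentration in operator norm for non-linear $d\times d$ matrix functionals, with the optimal factor $\sqrt{\log d}$. In view of the recent solution of the scalar problem, both properties hold for a log-concave measure exactly when its linear functionals are subgaussian.
\end{abstract}
\vspace{15pt}
{\bf AMS 2020 Subject Classification:} 60E15; 60B20; 39B62; 52A23; 94A17.\par\vspace{8pt}
\noindent{\bf Key Words:} complete logarithmic Sobolev inequality; log-concave measures; matrix concentration; hypercontractivity; chaining.\par\vspace{15pt}

\section{Introduction}

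Consider a random vector $X$ in $\rr^n$ whose law $\mu$ satisfies the Logarithmic Sobolev Inequality (LSI)
\begin{equation}
\Ent_\mu(h^2)\le 2C\,\ee_\mu|\nabla h|^2
\label{lsi}
\end{equation}
for all smooth $h$, and write $\CLS(\mu)$ for the best constant. Let $F$ be a Lipschitz map from $\rr^n$ to the space $\hh_d$ of $d\times d$ Hermitian matrices, such that
\begin{equation}
\sum_{i=1}^n(\partial_iF)^2\le v\,\Id .
\label{lip}
\end{equation}
When $d=1$, Herbst's argument shows that $F(X)$ has Gaussian tails. When $X$ is Gaussian and $F$ is linear, the non-commutative Khintchine inequality bounds the operator norm of $F(X)-\ee F(X)$. The natural common extension of these two facts is
\begin{equation}
\ee\|F(X)-\ee F(X)\|\le C\sqrt{\CLS(\mu)\,v\,\log(2d)},
\label{goal}
\end{equation}
with $C$ universal. It would follow if (\ref{lsi}) extended to matrix-valued functions of every size with a comparable constant. Such an extension is called a {\it complete} LSI. It was introduced by Gao, Junge and LaRacuente \cite{GJL}, and it is the form of the inequality needed for the transference to quantum Markov semigroups.

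For the Poincar\'e inequality, the passage from scalars to matrices costs nothing, see Garg, Kathuria and Srivastava \cite{GKS} and Huang and Tropp \cite{HT1}. It leads to exponential tails, and to (\ref{goal}) with $\log(2d)$ in place of $\sqrt{\log(2d)}$ (Aoun, Banna and Youssef \cite{ABY}, and \cite{HT1}). The role of the LSI is left open in \cite{HT1}. Under a strictly positive curvature bound, the complete LSI was proved by Li, Junge and LaRacuente \cite{LJL}, and subgaussian matrix concentration by Huang and Tropp \cite{HT2}. For a uniformly convex potential the latter also follows from Caffarelli's contraction theorem. This observation of van Handel is reported in \cite{HT1}, with the comment that it does not seem to go further. Without positive curvature, Brannan, Gao and Junge \cite{BGJ} and Gao, Junge, LaRacuente and Li \cite{GJLL} bound the complete constant by a mixing time in the uniform norm. That time is not controlled by $\CLS$: it grows with $n$ for the cube and is infinite for the Gaussian law. We refer also to Gao and Wang \cite{GW} for a criterion based on conditional hyperboundedness, and to Ercan \cite{Erc} for Lorentzian laws on finite sets.
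\vskip 5pt

In this paper we settle the question for all log-concave measures, that is for
$$
d\mu(x)=e^{-V(x)}dx,\qquad V:\rr^n\to\rr\cup\{+\infty\}\ \text{convex}.
$$
This class contains the uniform measure on any convex body. We prove that the scalar and the complete LSI constants agree up to a universal factor, and we deduce (\ref{goal}). The scalar constant of such a measure is now understood: as conjectured by Bizeul \cite{Biz} and recently proved in \cite{OAI}, it is comparable to the subgaussian constant of the linear functionals. Our theorem does not use that result. Combined with it, it gives the matrix-valued form of Bizeul's conjecture. For measures that are not log-concave we do not decide whether (\ref{lsi}) implies (\ref{goal}).
\vskip 5pt

The proof goes as follows. If the complete constant were very large, the logarithmic gradient of a nearly extremal function would hardly change when Gaussian noise is added to $X$. Pairing this gradient with the function gives an ordinary random vector of $\rr^n$, which is strongly correlated with $X$. A Gaussian linearization bounds the complexity of this vector given a noisy copy of $X$, and it does so at two different noise levels. The scalar LSI, through hypercontractivity, shows that a vector which is simple given either of the two copies is simple unconditionally. Such a vector cannot be strongly correlated with the subgaussian vector $X$.

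To avoid logarithmic losses, complexity has to be measured at all scales at once. We use for this the integrated Bayes risk, which is central in the recent information-theoretic proofs of Talagrand's majorizing measure theorem \cite{Tal} by Zadik \cite{Zad} and by Khribch and Ch\'erief-Abdellatif \cite{KC}, after the work of Liu \cite{Liu}.
\vskip 5pt

The complete LSI is stated in Section 2 and the concentration inequalities in Section 3. Section 4 contains the a priori estimates, and the main results are proved in Section 5.

\section{Complete LSI for log-concave measures}

For $d\ge1$ and $0<\varepsilon<1$, let $\Adm$ be the set of $C^1$ maps $\rho:\rr^n\to\hh_d$ with bounded gradient and such that $\varepsilon\,\Id\le\rho\le\varepsilon^{-1}\Id$. The entropy of a bounded positive definite random matrix $R$ is
$$
\Ent(R)=\ee\tr(R\log R)-\tr\big(\ee R\,\log\ee R\big).
$$
For $\rho\in\Adm$ and $X$ of law $\mu$, put $\Ent_\mu(\rho)=\Ent(\rho(X))$, and define the Fisher information
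$$
J_\mu(\rho)=\sum_{i=1}^n\int\tr\big(\partial_i\rho\;\partial_i(\log\rho)\big)\,d\mu .
$$
The complete LSI constant $\CCLS(\mu)$ is the least $C$ such that
\begin{equation}
\Ent_\mu(\rho)\le\frac C2\,J_\mu(\rho)
\label{clsi}
\end{equation}
for all $d$, all $\varepsilon$ and all $\rho\in\Adm$. (This inequality is also called the complete modified LSI.) For $d=1$ and $\rho=h^2$ it is (\ref{lsi}), up to a standard approximation. Hence $\CLS(\mu)\le\CCLS(\mu)$.

Our main result is the converse.

\begin{thm}\label{main}
For every $n\ge1$ and every log-concave probability measure $\mu$ on $\rr^n$,
$$
\CCLS(\mu)\le 10^{17}\,\CLS(\mu).
$$
\end{thm}

\begin{rem}
We have not tried to optimize the numerical factor. It is written out so that its independence of $n$, $d$ and $\mu$ can be checked.
\end{rem}

\begin{rem}
Suppose that $\tr\rho(x)=1$ for all $x$. Then $\Ent_\mu(\rho)$ is the Holevo information that a quantum system in the state $\rho(X)$ carries about $X$. The scalar LSI applies directly only to the outcome of a measurement of this system, and the information in such an outcome may be far smaller.
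\end{rem}

Let $\sigma^2(\mu)$ be the least $\kappa$ such that $X-\ee X$ is $\kappa$-subgaussian, where a random vector $\zeta$ is called {\it $\kappa$-subgaussian} if
$$
\ee\, e^{\langle u,\zeta\rangle}\le e^{\kappa|u|^2/2}\qquad\text{for all }u.
$$
Herbst's argument gives $\sigma^2(\mu)\le\CLS(\mu)$. By \cite[Theorem 1.1]{OAI}, $\CLS(\mu)\le C\sigma^2(\mu)$ for every log-concave $\mu$, with $C$ universal. Theorem \ref{main} therefore yields

\begin{cor}\label{subg}
There is a universal constant $C$ such that, for every log-concave probability measure $\mu$,
$$
\sigma^2(\mu)\le\CCLS(\mu)\le C\,\sigma^2(\mu).
$$
\end{cor}

Lee and Vempala \cite{LV} proved that $\CLS(\mu)\le CD$ when $\mu$ is log-concave, has identity covariance and has a support of diameter $D$. In the same way we get

\begin{cor}
If $\mu$ is log-concave with identity covariance and its support has diameter $D$, then $\CCLS(\mu)\le CD$, with $C$ universal.
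\end{cor}

\section{Concentration for non-linear matrix functionals}

We turn to the random matrix $F(X)$. Throughout, $\|\cdot\|$ without a subscript is the operator norm.

\begin{thm}\label{conc}
Let $X$ have a log-concave law $\mu$ satisfying the LSI (\ref{lsi}), and put $\Lambda=10^{17}\CLS(\mu)$. Let $F:\rr^n\to\hh_d$ be Lipschitz, and suppose that $\sum_i(\partial_iF)^2\le\Sigma$ almost everywhere for a fixed matrix $\Sigma$. Then for every $H\in\hh_d$,
\begin{equation}
\ee\tr\exp\big(H+F(X)-\ee F(X)\big)\le\tr\exp\Big(H+\frac\Lambda2\,\Sigma\Big).
\label{laplace}
\end{equation}
\end{thm}

Take $H=0$ and apply this to $\pm\theta F$. Under (\ref{lip}) we obtain
$$
\ee\, e^{\theta\|F(X)-\ee F(X)\|}\le 2d\,e^{\Lambda v\theta^2/2},\qquad\theta>0 .
$$
The inequalities of Markov and Jensen then give

\begin{cor}\label{tails}
Let $X$ and $\Lambda$ be as in Theorem \ref{conc}, and let $F$ satisfy (\ref{lip}). Then for all $r>0$,
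$$
\pp\big(\|F(X)-\ee F(X)\|\ge r\big)\le 2d\exp\Big(-\frac{r^2}{2\Lambda v}\Big),
$$
and
$$
\ee\|F(X)-\ee F(X)\|\le\sqrt{2\Lambda v\log(2d)} .
$$
\end{cor}

\begin{rem}
The order $\sqrt{\log d}$ is attained for $n=d$, $X$ standard Gaussian and $F(x)={\rm diag}(x_1,\dots,x_d)$. For the same $F$ and independent exponential coordinates, the norm has order $\log d$. So log-concavity and a Poincar\'e inequality would not be enough.
\end{rem}

\begin{rem}
By \cite{OAI}, $\Lambda$ may be replaced by $C\sigma^2(\mu)$. Conversely, (\ref{laplace}) for $d=1$ and linear $F$ forces $\Lambda\ge\sigma^2(\mu)$. For a log-concave vector, the tails of the real linear functionals thus determine the best constant in (\ref{laplace}), up to a universal factor.
\end{rem}

\begin{rem}
It is known that a complete LSI implies concentration, see \cite{GJL}, and \cite{Erc} for an inequality of the form (\ref{laplace}) on finite state spaces. The new ingredient in Theorem \ref{conc} is Theorem \ref{main}. We give a short direct deduction in Section \ref{herbst}.
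\end{rem}

\section{A priori estimates}

We first fix the notation. For a positive definite $r\in\hh_d$, let
$$
K_r(a)=\int_0^1r^u\,a\,r^{1-u}\,du,\qquad a\in\hh_d .
$$
This is the differential of $\exp$ at $\log r$, so $K_r^{-1}$ is the differential of $\log$ at $r$. For two $m$-tuples $A,B$ of Hermitian matrices, set
$$
(A,B)=\sum_i\tr(A_iB_i),\qquad \langle A,B\rangle_r=(A,K_rB),
$$
$$
\|A\|_r^2=\langle A,A\rangle_r,\qquad \|B\|_{r,*}^2=(B,K_r^{-1}B).
$$
These two Hilbert norms are dual for the pairing $(\cdot,\cdot)$. The Hessian of $r\mapsto\tr(r\log r)$ is $\|\cdot\|_{r,*}^2$, and
$$
J_\mu(\rho)=\int\|\nabla\log\rho\|_\rho^2\,d\mu=\int\|\nabla\rho\|_{\rho,*}^2\,d\mu .
$$
The eigenvalues of $K_r$ are the logarithmic means of pairs of eigenvalues of $r$. Hence they lie between the extreme eigenvalues of $r$, and
\begin{equation}
\|A\|_r^2\le\tr\Big(r\sum_iA_i^2\Big).
\label{mean}
\end{equation}
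We shall use two theorems of Lieb \cite{Lie}:
\begin{equation}
r\mapsto\|A\|_r^2\ \text{ is concave},\qquad (r,B)\mapsto\|B\|_{r,*}^2\ \text{ is jointly convex}.
\label{lieb}
\end{equation}
A real $m\times m$ matrix $M$ acts on tuples by $(MA)_i=\sum_jM_{ij}A_j$, and this action commutes with $K_r$. If $M$ is symmetric and $0\le M\le\Id$, it acts as a positive self-adjoint contraction for both norms.

The letter $G$ always denotes a standard Gaussian vector, and $\gamma_h$ is the law of $\sqrt h\,G$. We write $I(\cdot\,;\cdot)$ for mutual information and $\KL$ for relative entropy.
\vskip 5pt

We begin with the Gaussian case. Part (i) is known, see \cite{LJL}. The proof is the martingale argument of Capitaine, Hsu and Ledoux \cite{CHL}.

\begin{lem}\label{gauss}
Let $G$ be standard Gaussian in $\rr^m$.

{\rm(i)} If $\rho:\rr^m\to\hh_d$ is Lipschitz and $\varepsilon\,\Id\le\rho\le\varepsilon^{-1}\Id$, then $\Ent_{\gamma_1}(\rho)\le\frac12J_{\gamma_1}(\rho)$.

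{\rm(ii)} Let $R$ be a random matrix on the same probability space as $G$, with $\varepsilon\,\Id\le R\le\varepsilon^{-1}\Id$. For every deterministic $m$-tuple $A$,
$$
\ee\sum_iG_i\tr(RA_i)\le\|A\|_{\ee R}\,\sqrt{2\,\Ent(R)} .
$$
\end{lem}

\begin{proof}
In (ii), replacing $R$ by $\ee[R|G]$ preserves the left side and $\ee R$, and does not increase the entropy. So in both parts we may assume that $R=\rho(W_1)$, where $W$ is a Brownian motion and $G=W_1$. Write
$$
R_u:=\ee[R\,|\,W_s,\,s\le u]=\ee R+\sum_i\int_0^u\Theta_{s,i}\,dW_{s,i}.
$$
By It\^o's formula,
$$
\Ent(R)=\frac12\,\ee\int_0^1\|\Theta_u\|_{R_u,*}^2\,du .
$$
If $\rho$ is Lipschitz, then $\Theta_u=\ee[\nabla\rho(W_1)\,|\,W_s,\,s\le u]$, and (i) follows from the joint convexity in (\ref{lieb}). The left side of (ii) equals
$$
\ee\int_0^1(A,\Theta_u)\,du\le\Big(\ee\int_0^1\|A\|_{R_u}^2du\Big)^{1/2}\sqrt{2\,\Ent(R)},
$$
and $\ee\|A\|_{R_u}^2\le\|A\|_{\ee R}^2$ by concavity.
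\end{proof}

The next lemma is proved as in the scalar case \cite{Cha}.

\begin{lem}\label{conv}
If $\nu$ satisfies (\ref{clsi}) on $\Adm$ with constant $C$, then $\nu*\gamma_h$ satisfies it on $\Adm$ with constant $C+h$. In particular $\CLS(\nu*\gamma_h)\le\CLS(\nu)+h$.
\end{lem}

\begin{proof}
Put $P_h\rho(x)=\ee\rho(x+\sqrt h\,G)$. This function belongs to $\Adm$, and
$$
\Ent_{\nu*\gamma_h}(\rho)=\int\Ent_{\gamma_h}\big(\rho(x+\cdot)\big)\,d\nu(x)+\Ent_\nu(P_h\rho).
$$
The first term is at most $\frac h2J_{\nu*\gamma_h}(\rho)$ by Lemma \ref{gauss}. The second is at most $\frac C2J_\nu(P_h\rho)$, and $J_\nu(P_h\rho)\le J_{\nu*\gamma_h}(\rho)$ by joint convexity.
\end{proof}

Log-concavity enters only through the following lemma. For real functions, the monotonicity $J_{\nu*\gamma_h}(\tilde\rho)\le J_\nu(\rho)$ contained in it is known, see Wibisono \cite{Wib} and the related results of Klartag and Putterman \cite{KP} and Klartag and Ordentlich \cite{KO}. We need a matrix version with a remainder term. Representing a covariance through a transport map is a familiar device from the theory of Stein kernels, compare \cite{Fat}.

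\begin{lem}\label{parallel}
Let $X$ have a log-concave law $\nu$, let $Y=X+\sqrt h\,G$ with $G$ independent of $X$, and put $\zeta=X-\ee[X|Y]$. For $\rho\in\Adm$, let $\tilde\rho(y)=\ee[\rho(X)|Y=y]$. Then $\tilde\rho\in\Adm$, the vector $\zeta$ is $h$-subgaussian conditionally on $Y$, and
\begin{equation}
h\,\partial_i\tilde\rho(Y)=\ee[\zeta_i\,\rho(X)\,|\,Y],
\label{tweedie}
\end{equation}
\begin{equation}
\Ent_\nu(\rho)-\Ent_{\nu*\gamma_h}(\tilde\rho)=\ee\,\Ent\big(\rho(X)\,|\,Y\big)\le\frac h2\,J_\nu(\rho),
\label{localent}
\end{equation}
\begin{equation}
\ee\big\|\nabla\log\tilde\rho(Y)-\nabla\log\rho(X)\big\|_{\rho(X)}^2\le3\big(J_\nu(\rho)-J_{\nu*\gamma_h}(\tilde\rho)\big).
\label{remainder}
\end{equation}
\end{lem}

\begin{proof}
The law $\nu_y$ of $X$ given $Y=y$ is proportional to $e^{-|x-y|^2/2h}d\nu(x)$. Hence $\tilde\rho$ is smooth, and differentiation in $y$ gives (\ref{tweedie}).

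Fix $y$. The measure $\nu_y$ has a log-concave density with respect to $\gamma_h$. By Caffarelli's theorem \cite{Caf}, it is the law of $X'=\sqrt h\,T(G)$, where $T$ is a $1$-Lipschitz gradient of a convex function. The matrix $M=\nabla T$ exists almost everywhere, is symmetric and satisfies $0\le M\le\Id$. Gaussian concentration gives the subgaussian property. Lemma \ref{gauss}(i), applied to $\rho(\sqrt h\,T)$, gives $\Ent_{\nu_y}(\rho)\le\frac h2J_{\nu_y}(\rho)$. Averaging in $y$ proves (\ref{localent}).

Let $G_u=uG+\sqrt{1-u^2}\,G'$, with $G'$ an independent copy of $G$. For Lipschitz $f$ and $g$ we have the classical identity
$$
{\rm Cov}\big(f(G),g(G)\big)=\int_0^1\ee\langle\nabla f(G),\nabla g(G_u)\rangle\,du .
$$
Together with (\ref{tweedie}), it gives
\begin{equation}
\nabla\tilde\rho(y)=\int_0^1\ee\big[M(G_u)M(G)\nabla\rho(X')\big]\,du .
\label{rep}
\end{equation}
In particular $\nabla\tilde\rho$ is bounded, so $\tilde\rho\in\Adm$.

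A positive contraction $M$ of a Hilbert space satisfies $|Mb|^2\le|b|^2-|b-Mb|^2$. For two such operators it follows that
\begin{align*}
2\langle M_1a,M_2b\rangle
&\le|a|^2+|b|^2-|a-M_1a|^2-|M_1a-M_2b|^2-|M_2b-b|^2\\
&\le|a|^2+|b|^2-\tfrac13|a-b|^2 .
\end{align*}
Take $A=\nabla\log\tilde\rho(y)$ and $B=\nabla\log\rho(X')$. By (\ref{rep}),
\begin{align*}
2\|A\|_{\tilde\rho(y)}^2=2\big(A,\nabla\tilde\rho(y)\big)
&=2\int_0^1\ee\big\langle M(G_u)A,M(G)B\big\rangle_{\rho(X')}\,du\\
&\le\ee\|A\|_{\rho(X')}^2+\ee\|B\|_{\rho(X')}^2-\tfrac13\,\ee\|A-B\|_{\rho(X')}^2 .
\end{align*}
By concavity, $\ee\|A\|_{\rho(X')}^2\le\|A\|_{\tilde\rho(y)}^2$. Averaging in $y$ yields (\ref{remainder}).
\end{proof}

We now introduce our measure of complexity. For a bounded random vector $\xi$ and an independent $G$, put
$$
m_\xi(s)=\ee\big|\xi-\ee[\xi\,|\,s\xi+G]\big|^2,\qquad i_\xi(s)=I(\xi\,;s\xi+G),\qquad w(\xi)=\int_0^\infty m_\xi(s)\,ds .
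$$
The function $m_\xi$ is non-increasing, and $i_\xi(s)=\int_0^su\,m_\xi(u)\,du$ by the identity of Guo, Shamai and Verd\'u \cite{GSV}. Consequently
\begin{equation}
\frac{s^2}2\,m_\xi(s)\le i_\xi(s)\le\frac{s^2}2\,\ee|\xi|^2,
\label{immse}
\end{equation}
and $w(\xi)=\int_0^\infty i_\xi(s)s^{-2}ds$ by Fubini's theorem. By the monotonicity of $m_\xi$ and $i_\xi$, for every $\beta>0$,
\begin{equation}
\sum_{k\in\zz}2^km_\xi(2^k)\le2\,w(\xi),\qquad\sum_{k\in\zz}2^{-k}\,i_\xi(\beta2^k)\le2\beta\,w(\xi).
\label{dyadic}
\end{equation}
For vectors $\xi_1,\dots,\xi_4$ with an arbitrary joint law (some of them may be zero), we also have
\begin{equation}
i_{\xi_1+\dots+\xi_4}(s)\le\sum_{l=1}^4i_{\xi_l}(2s).
\label{subadd}
\end{equation}
Indeed, let $U_l=2s\xi_l+G^{(l)}$ with independent noises. Then $\frac12\sum_lU_l$ is an observation of $\sum_l\xi_l$ at level $s$, and $I((\xi_l)_l;(U_l)_l)\le\sum_lI(\xi_l;U_l)$ by subadditivity of differential entropy.

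Given another random variable $Y$, we denote by $m_{\xi|Y}$, $i_{\xi|Y}$ and $w(\xi|Y)$ the averages over $Y$ of these quantities for the conditional law of $\xi$. Thus $i_{\xi|Y}(s)=I(\xi\,;s\xi+G\,|\,Y)$, and (\ref{immse})--(\ref{subadd}) hold for the conditional versions as well.

Finally, if $\zeta$ is $\kappa$-subgaussian and $U$ is any random variable, then
\begin{equation}
\ee\big|\ee[\zeta|U]\big|^2\le2\kappa\,I(\zeta\,;U).
\label{russo}
\end{equation}
This is the inequality of Russo and Zou \cite{RZ} in vector form. It follows from the variational formula for relative entropy, with the test function $\kappa^{-1}(\langle\zeta,b\rangle-\frac12|b|^2)$, where $b=\ee[\zeta|U]$.

The next lemma converts matrix entropy into a bound on an ordinary random vector. The inequality (\ref{fernique}) in its proof is part of \cite[Theorem 1]{KC}, and is the version for a prescribed law of an argument of Zadik \cite{Zad}. We include the short proof.

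\begin{lem}\label{width}
Let $R$ be a random matrix with $\varepsilon\,\Id\le R\le\varepsilon^{-1}\Id$, let $A$ be a deterministic $m$-tuple, and let $\xi=(\tr(RA_i))_{i\le m}$. Then
$$
w(\xi)\le2\,\|A\|_{\ee R}\,\sqrt{2\,\Ent(R)} .
$$
\end{lem}

\begin{proof}
Let $G$ be independent of $\xi$, and for $s\ge0$ put
$$
\Phi(s)=\sup_{\xi'}\Big\{\ee\langle\xi',G\rangle-\frac s2\,\ee|\xi'-\xi|^2\Big\}=\sup_{\xi'}\ee\langle\xi',s\xi+G\rangle-s\,\ee|\xi|^2 .
$$
The supremum is over all $\xi'$ with the law of $\xi$, coupled in any way with $(\xi,G)$. The choice $\xi'=\xi$ shows that $\Phi\ge0$. By the second expression, at level $s$ we may restrict to those $\xi'$ which are conditionally independent of $\xi$ given $s\xi+G$. These satisfy $\ee|\xi'-\xi|^2\ge m_\xi(s)$. Using them as competitors at a level $u<s$, we find
$$
\Phi(u)\ge\Phi(s)+\frac{s-u}2\,m_\xi(s).
$$
Summing along a grid whose mesh tends to $0$, we obtain
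\begin{equation}
w(\xi)\le2\,\Phi(0)=2\sup_{\xi'}\ee\langle\xi',G\rangle .
\label{fernique}
\end{equation}
Any coupling of $\xi'$ and $G$ extends to a coupling with a copy $R'$ of $R$ such that $\xi'_i=\tr(R'A_i)$. We conclude by Lemma \ref{gauss}(ii).
\end{proof}

The last lemma explains how the scalar LSI removes a conditioning. It rests on Gross's argument \cite{Gro} and on the entropic form of hypercontractivity \cite{CC,Nai}.

\begin{lem}\label{twoviews}
Suppose that the law of $Y$ satisfies (\ref{lsi}) with constant $c$. Let $Z=Y+\sqrt h\,G$, with $G$ independent of $Y$ and $h\ge3c$. Then every bounded random vector $D$ on the same probability space satisfies
$$
i_D(s)\le2\,i_{D|Y}(s)+2\,i_{D|Z}(s),\qquad s>0 .
$$
\end{lem}

\begin{proof}
Let $f$ be smooth, bounded and bounded away from $0$, with bounded derivatives. For $0\le r\le h$, let $\nu_r$ be the law of $Y+\sqrt r\,G$, and put
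$$
f_r=P_{h-r}f,\qquad q=q(r)=1+\frac{c+h}{2(c+r)},\qquad N(r)=\int f_r^{q}\,d\nu_r .
$$
The heat equation gives
$$
\frac d{dr}\,\frac{\log N(r)}{q(r)}=\frac1{q^2N}\Big(q'\,\Ent_{\nu_r}(f_r^q)+\frac{q-1}2\,J_{\nu_r}(f_r^q)\Big).
$$
This is non-negative, because $q'=-(q-1)/(c+r)$ and $\CLS(\nu_r)\le c+r$. Since $q(0)\ge3$ and $q(h)=3/2$, we get $\|P_hf(Y)\|_{L^3}\le\|f(Z)\|_{L^{3/2}}$. By H\"older's inequality and approximation, for bounded non-negative $f$ and $g$,
$$
\ee\,g(Y)f(Z)\le\|g(Y)\|_{L^{3/2}}\,\|f(Z)\|_{L^{3/2}} .
$$
Let $P$ be the law of $(Y,Z)$ and let $Q$ be any other law. For bounded $\varphi$ and $\psi$, the variational formula and the last inequality give
$$
\tfrac23\,\ee_Q\big[\varphi(Y)+\psi(Z)\big]\le\KL(Q|P)+\tfrac23\log\ee_P\,e^{\varphi(Y)}+\tfrac23\log\ee_P\,e^{\psi(Z)} .
$$
Taking the supremum over $\varphi$ and $\psi$, we get
$$
\KL(Q_Y|P_Y)+\KL(Q_Z|P_Z)\le\tfrac32\,\KL(Q|P).
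$$
Now let $U=sD+G'$, with $G'$ standard Gaussian and independent of $(Y,Z,D)$. Take for $Q$ the law of $(Y,Z)$ given $U$, and average. This gives
$$
I(U;Y)+I(U;Z)\le\tfrac32\,I\big(U;(Y,Z)\big)\le\tfrac32\,i_D(s).
$$
By the chain rule, $I(U;Y)=i_D(s)-i_{D|Y}(s)$, and similarly for $Z$. All the terms are finite, and the lemma follows.
\end{proof}

\section{Proofs}

Let $X$ have law $\mu$ and let $W$ be an independent Brownian motion in $\rr^n$. For $\rho\in\Adm$ and $s>0$ we write
$$
\mu_s=\mu*\gamma_s,\qquad\rho_s(y)=\ee[\rho(X)\,|\,X+W_s=y],\qquad J_s=J_{\mu_s}(\rho_s),
$$
and $J_0=J_\mu(\rho)$. If $\mu$ is log-concave, so is $\mu_s$, by Pr\'ekopa's theorem. By the Markov property, Lemma \ref{parallel} applies to $(\mu_s,\rho_s)$ with $\tilde\rho=\rho_{s+h}$. In particular $\rho_s\in\Adm$, and $s\mapsto J_s$ is non-increasing.

The main step is the following proposition. It says that $J_s$ cannot stay close to $J_0$ for a long time.

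\begin{prop}\label{key}
Let $\mu$ be log-concave with $\CLS(\mu)\le1$. For every $\rho\in\Adm$ and every $t\ge1$,
$$
J_t^2\le5\cdot10^4\,J_0\Big(\frac{J_0}{\sqrt t}+J_t-J_{9t}\Big).
$$
\end{prop}

\subsection{Proof of Proposition \ref{key}}

There are four steps. We first write $tJ_t$ as a correlation with a vector of small conditional complexity. We then split this vector into scales. At each scale Lemma \ref{twoviews} bounds the unconditional complexity, and it remains to add up the scales.

We may assume $J_0>0$. Fix $\delta>0$ such that $\delta^2J_0\ge3(J_t-J_{9t})$, and put $\omega=\sqrt t\,J_0$.
\vskip 8pt

{\it Step 1. Reduction to random vectors.} Set
$$
Y=X+W_t,\qquad Z=X+W_{9t},\qquad\zeta=X-\ee[X|Y],
$$
$$
A=\nabla\log\rho_t(Y),\qquad A'=\nabla\log\rho_{9t}(Z).
$$
The law of $X$ given $(Y,Z)$ is its law given $Y$. By (\ref{remainder}), applied to $(\mu_t,\rho_t)$ with $h=8t$,
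\begin{equation}
\ee\|A-A'\|_{\rho_t(Y)}^2\le\delta^2J_0 .
\label{close}
\end{equation}
For $x\in\rr^n$ define the bounded random vectors
$$
a(x)=\big(\tr(\rho(x)A_i)\big)_{i\le n},\qquad a'(x)=\big(\tr(\rho(x)A'_i)\big)_{i\le n},
$$
$$
\xi(x)=\Big(a(x),\frac{a(x)-a'(x)}\delta\Big)\in\rr^{2n}.
$$
The function $a(\cdot)$ is determined by $Y$, the function $a'(\cdot)$ by $Z$, and $\xi(\cdot)$ by $(Y,Z)$. By (\ref{tweedie}),
\begin{equation}
\ee\langle a(X),\zeta\rangle=t\,\ee\big(A,\nabla\rho_t(Y)\big)=tJ_t .
\label{corr}
\end{equation}

Apply Lemma \ref{width} to $R=\rho(X)$ conditionally on $Y$. By the Cauchy--Schwarz inequality and (\ref{localent}),
$$
w(a(X)|Y)\le2\Big(\ee\|A\|_{\rho_t(Y)}^2\Big)^{1/2}\Big(2\,\ee\,\Ent(\rho(X)|Y)\Big)^{1/2}\le2\sqrt{J_t}\,\sqrt{tJ_0}.
$$
Conditionally on $Z$, the same argument gives $w(a'(X)|Z)\le2\sqrt{J_{9t}}\sqrt{9tJ_0}$. Conditionally on $(Y,Z)$ we use the $2n$-tuple $(A,(A-A')/\delta)$, whose mean square norm at $\rho_t(Y)$ is at most $2J_0$ by (\ref{close}). Altogether,
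\begin{equation}
w(a(X)|Y)\le2\omega,\qquad w(a'(X)|Z)\le6\omega,\qquad w(\xi(X)|Y,Z)\le3\omega .
\label{widths}
\end{equation}

We shall use two different subgaussian bounds on $\zeta$. Conditionally on $(Y,Z)$, it is $t$-subgaussian by Lemma \ref{parallel}. Unconditionally it is $4$-subgaussian. Indeed $X-\ee X$ is $1$-subgaussian by Herbst's argument, so is $\ee[X|Y]-\ee X$ by Jensen's inequality, and the Cauchy--Schwarz inequality applies to their difference.
\vskip 8pt

{\it Step 2. Decomposition into scales.} Let $\widetilde W$ be an independent Brownian motion in $\rr^{2n}$, and put
$$
O_r=r\,\xi(X)+\widetilde W_r,\qquad\FF_k=\sigma\big(Y,Z,(O_r)_{r\le4^k}\big),\quad k\in\zz .
$$
Given $(Y,Z)$, the endpoint $2^{-k}O_{4^k}=2^k\xi(X)+2^{-k}\widetilde W_{4^k}$ is a sufficient statistic for $X$. Therefore
\begin{align*}
m_k&:=\ee\big|\xi(X)-\ee[\xi(X)|\FF_k]\big|^2=m_{\xi(X)|Y,Z}(2^k),\\
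i_k&:=I\big(X\,;(O_r)_{r\le4^k}\,\big|\,Y,Z\big)=i_{\xi(X)|Y,Z}(2^k).
\end{align*}
By (\ref{dyadic}) and (\ref{widths}),
\begin{equation}
\sum_k2^km_k\le6\omega,\qquad\sum_k2^{-k}i_{k+1}\le12\omega .
\label{sums}
\end{equation}
By (\ref{russo}), applied conditionally on $(Y,Z)$,
\begin{equation}
\ee\big|\ee[\zeta|\FF_k]\big|^2\le2t\,i_k .
\label{condmean}
\end{equation}

Conditionally on all the preceding variables, draw independent points $X_k$, $k\in\zz$, where $X_k$ follows the law of $X$ given $\FF_k$. They have three properties.
\begin{itemize}
\item[(a)] $(X_k,Y,Z)$ has the law of $(X,Y,Z)$.
\item[(b)] Given $\FF_{k+1}$, the pair $(X_k,X_{k+1})$ is independent of $X$.
\item[(c)] Given $\FF_k$, the points $X_k$ and $X_{k+1}$ are independent, and both follow the law of $X$ given $\FF_k$.
\end{itemize}
Put
$$
D_k=a(X_{k+1})-a(X_k),\qquad D'_k=a'(X_{k+1})-a'(X_k).
$$
By (c), $\ee|\xi(X_{k+1})-\xi(X_k)|^2=2m_k$, so that
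\begin{equation}
\ee|D_k|^2\le2m_k,\qquad\ee|D_k-D'_k|^2\le2\delta^2m_k .
\label{incr}
\end{equation}
Moreover $\ee\langle a(X_k),\zeta\rangle=\ee\langle\ee[a(X)|\FF_k],\zeta\rangle$. As $k\to+\infty$ this tends to $tJ_t$ by (\ref{corr}), since $m_k\to0$. As $k\to-\infty$ it tends to $0$ by (\ref{condmean}), since $i_k\to0$. Hence
\begin{equation}
tJ_t=\sum_{k\in\zz}\ee\langle D_k,\zeta\rangle .
\label{chain}
\end{equation}
\vskip 5pt

{\it Step 3. Removal of the conditioning.} Put
$$
s_k=2^k\sqrt t,\qquad I_k=i_{D_k}(s_k).
$$
By (a), given $Y$, each of $a(X_k)$ and $a(X_{k+1})$ has the conditional law of $a(X)$. So (\ref{subadd}) gives
$$
i_{D_k|Y}(s_k)\le2\,i_{a(X)|Y}(2s_k).
$$
Given $Z$, we write instead $D_k=a'(X_{k+1})-a'(X_k)+(D_k-D'_k)$. By (a), (\ref{subadd}), (\ref{immse}) and (\ref{incr}),
$$
i_{D_k|Z}(s_k)\le2\,i_{a'(X)|Z}(2s_k)+4s_k^2\delta^2m_k .
$$
The law of $Y$ satisfies the LSI with constant $1+t$, and $8t\ge3(1+t)$. Lemma \ref{twoviews} thus applies to $(Y,Z)$ and gives
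$$
I_k\le4\,i_{a(X)|Y}(2s_k)+4\,i_{a'(X)|Z}(2s_k)+8s_k^2\delta^2m_k .
$$
We sum these bounds, using (\ref{dyadic}) with $\beta=2\sqrt t$, together with (\ref{widths}) and (\ref{sums}):
\begin{equation}
S:=\sum_k2^{-k}I_k\le16\sqrt t\,(2\omega+6\omega)+48\,t\delta^2\omega=\big(128\sqrt t+48\,t\delta^2\big)\,\omega .
\label{total}
\end{equation}
\vskip 5pt

{\it Step 4. Summation.} Let $U_k=s_kD_k+G$, with $G$ independent of everything else, and let $\widehat D_k=\ee[D_k|U_k]$. We split $D_k=\widehat D_k+(D_k-\widehat D_k)$.

For the first part we use the unconditional subgaussian bound. By data processing, $I(\zeta;U_k)\le I_k$. Hence (\ref{russo}) and (\ref{incr}) give
$$
\big|\ee\langle\widehat D_k,\zeta\rangle\big|=\big|\ee\big\langle\widehat D_k,\ee[\zeta|U_k]\big\rangle\big|\le\sqrt{2m_k}\,\sqrt{8I_k}=4\sqrt{m_kI_k}.
$$
For the second part we use the conditional bound. By (\ref{immse}),
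$$
\ee|D_k-\widehat D_k|^2=m_{D_k}(s_k)\le2I_k/s_k^2 .
$$
The vector $D_k-\widehat D_k$ is a function of $(Y,X_k,X_{k+1},G)$. By (b), it is independent of $\zeta$ given $\FF_{k+1}$. Hence, by (\ref{condmean}),
\begin{align*}
\big|\ee\langle D_k-\widehat D_k,\zeta\rangle\big|
&=\big|\ee\big\langle D_k-\widehat D_k,\ee[\zeta|\FF_{k+1}]\big\rangle\big|\\
&\le\frac{\sqrt{2I_k}}{2^k\sqrt t}\,\sqrt{2t\,i_{k+1}}=2^{1-k}\sqrt{I_k\,i_{k+1}} .
\end{align*}
Insert these two estimates in (\ref{chain}). The Cauchy--Schwarz inequality in $k$ and (\ref{sums}) yield
$$
tJ_t\le4\sqrt{6\omega S}+2\sqrt{12\omega S}\le17\sqrt{\omega S}.
$$
Since $\omega^2=tJ_0^2$, we deduce from (\ref{total}) that
$$
J_t^2\le289\,J_0^2\Big(\frac{128}{\sqrt t}+48\,\delta^2\Big).
$$
Let $\delta^2J_0$ decrease to $3(J_t-J_{9t})$. As $289\cdot144<5\cdot10^4$, the proposition is proved.\qed

\subsection{Proof of Theorem \ref{main}}

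We may assume that $\CLS(\mu)$ is finite and, after a dilation, that $\CLS(\mu)=1$. Fix $d$ and $\varepsilon$, and let $L$ be the best constant in (\ref{clsi}) on $\Adm$.

This constant is finite. Indeed, by Taylor's formula and the Poincar\'e inequality applied to each entry,
$$
\Ent_\mu(\rho)\le\frac1{2\varepsilon}\,\ee_\mu\tr(\rho-\ee_\mu\rho)^2\le\frac1{2\varepsilon}\,\ee_\mu(\nabla\rho,\nabla\rho)\le\frac1{2\varepsilon^2}\,J_\mu(\rho).
$$

Suppose that $L>10^{17}$, and choose $\rho\in\Adm$ with
$$
\Ent_\mu(\rho)>\frac{L-1}2\,J_0 .
$$
Then $J_0>0$, because $L$ is finite. For $s>0$ we have $\rho_s\in\Adm$, so Lemma \ref{conv} and (\ref{localent}) give
$$
\frac{L+s}2\,J_s\ge\Ent_{\mu_s}(\rho_s)\ge\Ent_\mu(\rho)-\frac s2\,J_0\ge\frac{L-1-s}2\,J_0 .
$$
Consequently
$$
J_0-J_s\le\frac{2s+1}L\,J_0 .
$$
Take $t=10^{10}$ and $s=9t$. We find
$$
(1-2\cdot10^{-6})\,J_0\le J_{9t}\le J_t\le J_0 .
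$$
Proposition \ref{key} now gives
$$
J_t^2\le5\cdot10^4\,\big(10^{-5}+2\cdot10^{-6}\big)\,J_0^2=\tfrac35\,J_0^2,
$$
which contradicts the previous line. Therefore $L\le10^{17}$ for all $d$ and $\varepsilon$.\qed

\subsection{Proof of Theorem \ref{conc}}\label{herbst}

We run Herbst's argument along a family of matrix densities with a fixed mean.
\vskip 8pt

{\it Step 1. Bounded functionals.} Suppose that $F$ is smooth and bounded, with bounded gradient, and that $\ee F(X)=0$. Put
$$
\mathcal Z=\ee\tr e^{H+F(X)},\qquad\tau=\mathcal Z^{-1}\,\ee\,e^{H+F(X)},
$$
so that $\tau$ is positive definite with trace one. For $\theta\in\rr$ and $b\in\hh_d$ let
$$
g(\theta,b)=\ee\tr e^{b+\theta F(X)}-\tr(\tau b).
$$
This function is smooth, and its Hessian in $b$ is positive definite. It tends to $+\infty$ as $\|b\|\to\infty$, because $F$ is bounded and $\tau>0$. So $g(\theta,\cdot)$ has a unique minimizer $b_\theta$, which is smooth in $\theta$ by the implicit function theorem. It is characterized by
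$$
\ee\,\pi_\theta(X)=\tau,\qquad\text{where }\ \pi_\theta=e^{b_\theta+\theta F}.
$$
In particular $b_0=\log\tau$ and $b_1=H-(\log\mathcal Z)\,\Id$. Define
$$
\psi(\theta)=g(\theta,b_\theta)-1+\tr(\tau\log\tau)=\tr\big(\tau(\log\tau-b_\theta)\big).
$$
Then $\psi'(\theta)=\ee\tr(\pi_\theta(X)F(X))$ and $\psi(0)=\psi'(0)=0$. Moreover
$$
\Ent_\mu(\pi_\theta)=\theta\psi'(\theta)-\psi(\theta).
$$
Since $\nabla\log\pi_\theta=\theta\nabla F$, inequality (\ref{mean}) gives $J_\mu(\pi_\theta)\le\theta^2\tr(\tau\Sigma)$. The function $\pi_\theta$ belongs to $\Adm$ for some $\varepsilon$. By Theorem \ref{main}, for $\theta>0$,
$$
\Big(\frac{\psi(\theta)}\theta\Big)'\le\frac\Lambda2\,\tr(\tau\Sigma).
$$
Integrating over $(0,1)$, we get $\psi(1)\le\frac\Lambda2\tr(\tau\Sigma)$, that is
$$
\log\mathcal Z\le\tr\Big(\tau\big(H+\tfrac\Lambda2\Sigma\big)\Big)-\tr(\tau\log\tau).
$$
By the Gibbs variational principle, the right side is at most $\log\tr\exp(H+\frac\Lambda2\Sigma)$. This is (\ref{laplace}).
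\vskip 8pt

{\it Step 2. Approximation.} Let $F$ be as in the theorem. Let $\phi_N$ be a smooth probability density supported in the ball of radius $1/N$, and put
$$
F_N(x)=(F*\phi_N)\big(N\tanh(x_1/N),\dots,N\tanh(x_n/N)\big).
$$
The function $F_N$ is smooth and bounded, with bounded gradient. Since $0\le\tanh'\le1$ and $(\partial_iF*\phi_N)^2\le(\partial_iF)^2*\phi_N$, it satisfies $\sum_i(\partial_iF_N)^2\le\Sigma$. Step 1 therefore applies to $F_N-\ee F_N(X)$.

We have $F_N\to F$ pointwise, and $\|F_N(x)\|\le C(1+|x|)$ with $C$ independent of $N$. Hence $\ee F_N(X)\to\ee F(X)$, and Fatou's lemma gives (\ref{laplace}) for $F$.\qed

\end{document}
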